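\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{proposition}{PROPOSITION}[section]
\newtheorem{corollary}{COROLLARY}[section]
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{definition}{DEFINITION}[section]
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Random Tur\'an Numbers]{The Order of the Random Tur\'an Number for Even Cycles and Complete Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the largest number of edges in an $H$-free subgraph of $G(n,p)$, when $H$ is an even cycle or a complete bipartite graph. The bounds of Morris and Saxton exceed the known constructions by a power of $\log n$ over a polynomially wide range of $p$. We remove this loss on the whole range, including the window where the two constructions have comparable size. For cycles, with high probability,
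$\ex(G(n,p),C_{2k})=O\big(n^{1+1/(2k-1)}(\log n)^{1/(2k-1)}+p^{1/k}n^{1+1/k}\big)$
for every $p$. This determines the order of magnitude for $C_6$ and $C_{10}$ at all densities. The analogous bound for $K_{s,t}$ locates its second transition up to a constant when $s\le 3$ or $t>(s-1)!$. The proof approximates a random extremal subgraph by a model with independent edges. We show that either this model loses entropy too quickly, or it has a block structure with a short description.

\textit{Keywords: Random Graphs, Tur\'an Problem, Mean-Field Approximations, Entropy, Hypergraph Containers}
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the random Tur\'an number $\ex(G(n,p),H)$, the largest number of edges in an $H$-free subgraph of the binomial random graph. For non-bipartite $H$, its asymptotic value above the threshold was found by \citet{CG} and \citet{Sch}. For bipartite $H$ these theorems only say that the extremal subgraph keeps a vanishing fraction of the edges. Quantitative work on this case began with even cycles \citep{Fur,HKL,KKS}.

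There are two ways to build a large $H$-free subgraph. The first selects edges at random while avoiding copies of $H$. For $H=C_{2k}$ it gives about $n^{1+1/(2k-1)}(\log n)^{1/(2k-1)}$ edges, once $p$ is polynomially above the threshold $n^{-1+1/(2k-1)}$. The second blows up a dense graph of large girth and keeps a matching between adjacent classes. It gives about $p^{1/k}n^{1+1/k}$ edges when suitable graphs exist. The values of $p$ where the first construction is better form the \emph{flat range}. \citet{KKS} proved that the first construction has the right order on an initial segment of this range. \citet{MS} proved an upper bound for all $p$, with $(\log n)^2$ in place of $(\log n)^{1/(2k-1)}$, and a similar bound for $K_{s,t}$. Their results leave open both the order of magnitude on the rest of the flat range and the point where that range ends. The general conjecture of \citet{McS} also leaves the power of the logarithm unspecified.

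The logarithmic loss comes from the container method \citep{BMS,ST}. About $\log n$ rounds are needed to shrink the complete graph to a useful container, and each round uses a fingerprint almost as large as the subgraph we want to exclude. We replace all but $O(\log\log n)$ of these rounds by a mean-field argument. We reveal random edges of a hypothetical large $H$-free subgraph and follow the conditional probabilities of its other edges. If the independent-edge model with these probabilities has many well-spread copies of $H$, then each revealed edge rules out many others. There is too little entropy for this to continue for long.

Our main contribution is an upper bound that equals, up to a constant, the sum of the sizes of the two constructions. The main obstacle arises near the end of the flat range. There the blow-up construction exists, and its independent-edge model has no well-spread family of copies of the required weight. We prove an inverse theorem, which says that any such model gives a constant fraction of its weight to a small union of complete bipartite blocks. There are few enough of these unions for a union bound.

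The method has several precedents. Quantitative mean-field bounds for subgraph counts go back to \citet{CD}. Conditioning on a few coordinates to obtain approximate independence is used by \citet{RT} and \citet{JKR}, and for lower tails by \citet{KS}. Closest to our entropy estimate is the work of \citet{KP}, who compute lower tails at the critical density as a mean-field cost plus a Poisson cost. We need a bound of Poisson order when each edge lies in an unbounded number of copies, and when the edge probabilities are concentrated on a polynomially sparse set.

Section 2 introduces the notation and the mean-field approximation. Section 3 states the main theorem and its two ingredients. Section 4 treats lower bounds, and Section 5 lists open questions. The proofs of the results of Section 3 are collected in the Appendix.

\section{The random Tur\'an problem and mean-field methods}

\subsection{Parameters and known bounds}
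Throughout, $H$ is $C_{2k}$ with $k\ge2$, or $K_{s,t}$ with $2\le s\le t$. We use the following parameters.
\[
\begin{array}{c|cccc}
H & r=e(H) & d & b & \gamma\\ \hline
C_{2k} & 2k & n^{1/(2k-1)} & n^{(k-1)/(2k-1)} & 1/k\\
K_{s,t} & st & n^{(s-1)(t-1)/(st-1)} & n^{(s-1)/(st-1)} & 1-1/s
\end{array}
\]
At $p=d/n$ the expected numbers of edges and of copies of $H$ are both of order $nd$. The flat range ends near $p=1/b$. In both cases $d=(n/b)^\gamma$, so that $p^\gamma n^{1+\gamma}=(pb)^\gamma nd$. We put $\omega=\min(b,d)$.

Constants depend only on $H$, and $n$ is large. We identify a graph with its edge set, and write w.h.p.\ for ``with probability tending to one''. In this notation, \citet[Theorem 1.8 and Section 7]{MS} prove that w.h.p.
\begin{equation}\label{eq:MS}
\ex(G(n,p),H)\le C\,nd\,\max\{(\log n)^2,(pb)^\gamma\}.
\end{equation}

\subsection{Mean-field approximation of a random $H$-free graph}\label{sec:mf}
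Let $\Gamma\subseteq K_n$ be fixed, and let $G$ be a random $H$-free subgraph of $\Gamma$ with exactly $m$ edges. Its law is arbitrary. Given $G$, draw $e_1,e_2,\dots$ independently and uniformly from $G$, and set
\[
P_\ell(f)=\Pr(f\in G\mid e_1,\dots,e_\ell),\qquad f\in\Gamma .
\]
The mean-field approximation at time $\ell$ is the model with independent edges and probabilities $P_\ell$. The sequence $(e_i)$ is exchangeable, $P_\ell(f)$ is a martingale, and $\mu_\ell=P_\ell/m$ is the conditional law of $e_{\ell+1}$. All values of $G$ have the same size, so Bayes' rule shows that $P_\ell$ depends only on the set $\{e_1,\dots,e_\ell\}$.

\subsection{Rich weightings and block graphs}
A \emph{weighting} is a function $P:K_n\to[0,1]$, which we also view as a symmetric matrix with zero diagonal. Its \emph{mass} is the sum of its values over edges, and its \emph{degrees} are its row sums. A \emph{restriction} of $P$ is obtained by setting some values to zero. We write $P^{\le\lambda}$ for the restriction to the edges of weight at most $\lambda$.

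Fix an order on the edges of $H$. A \emph{copy} is the tuple $(f_1,\dots,f_r)$ of their images under an injection $V(H)\to[n]$. Since $H$ has minimum degree at least two, the tuple determines the injection.

\begin{definition}\label{def:rich}
Given $m$, a weighting $P$ is \emph{$(M,V)$-rich} if there is a function $\theta:(K_n)^r\to[0,1]$, supported on copies, such that
\[
M':=\sum_{f_1,\dots,f_r}\theta(f_1,\dots,f_r)\prod_{i=1}^rP(f_i)\ge M
\]
and, for every nonempty $I\subsetneq[r]$ and every $(f_i)_{i\in I}$,
\begin{equation}\label{eq:codeg}
\sum_{(f_i)_{i\notin I}}\theta(f_1,\dots,f_r)\prod_{i\notin I}P(f_i)\le\frac{M'}{m}\,V^{4-3|I|}.
\end{equation}
\end{definition}

We call the left side of \eqref{eq:codeg} an \emph{$I$-codegree}. We may assume that $\theta$ vanishes on tuples containing an edge of weight zero. Hence $P$ is rich whenever one of its restrictions is. By scaling $\theta$ we may also assume that $M'=M$.

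A \emph{block} with sides $\Lambda,\Lambda'\subseteq[n]$ consists of all edges $uw$ with $u\in\Lambda$ and $w\in\Lambda'$. A \emph{block graph of complexity at most $z$} is a union of at most $z$ blocks, whose sides are taken from a list of nonempty sets of total size at most $z$. Complexity is subadditive under unions. For $z\le n^2$ there are $n^{O(z)}$ such graphs.

\section{Theoretical results}

\subsection{The upper bound}
Our main theorem replaces the exponent $2$ in \eqref{eq:MS} by $1/(r-1)$.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $2\le s\le t$ there is a constant $C$ such that, for every $p=p(n)\in[0,1]$, w.h.p.
\begin{align*}
\ex(G(n,p),C_{2k})&\le C\Big(n^{1+\frac1{2k-1}}(\log n)^{\frac1{2k-1}}+p^{\frac1k}n^{1+\frac1k}\Big),\\
\ex(G(n,p),K_{s,t})&\le C\Big(n^{2-\frac{s+t-2}{st-1}}(\log n)^{\frac1{st-1}}+p^{1-\frac1s}n^{2-\frac1s}\Big).
\end{align*}
\end{theorem}

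Both bounds have the form $C\,nd\,\big((\log n)^{1/(r-1)}+(pb)^\gamma\big)$. The constant does not depend on $p$. In particular, it stays bounded as $p$ approaches and crosses the end of the flat range.

\subsection{The mean-field approximation is rarely rich}
The first ingredient holds for every law of $G$.

\begin{theorem}\label{thm:entropy}
In the setting of Section \ref{sec:mf}, let $M,\lambda>0$ and $1\le V\le m^{1/3}$. Let $T\ge2rm/V^3$ be an integer, and let $\ell$ be uniform on $\{T,\dots,2T-1\}$, independently of everything else. Then
\[
\Pr\big(P_\ell^{\le\lambda}\text{ is $(M,V)$-rich}\big)\le C_r\left[\frac{m^rL}{T^{r-1}M}+\Big(\frac{m\log|\Gamma|}{TV}\Big)^{1/4}\right],
\]
where $L=1+\max\{0,\log(\lambda|\Gamma|/m)\}$.
\end{theorem}

We apply this with $m=Knd$, with $T$ of order $m$, and with $M$ of order $K^rnd$. The first term is then of order $L/K^{r-1}$. Since $L=O(\log n)$, this explains the exponent in Theorem \ref{thm:main}. Moreover, $L$ decreases as $\Gamma$ shrinks, and so the losses in repeated applications form a geometric series.

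\subsection{Weightings that are not rich}
The second ingredient is deterministic.

\begin{theorem}\label{thm:inverse}
There are constants $c>0$ and $a\ge v_1,v_2\ge1$ with the following property. Suppose that $R\ge\log n$, $R^a\le\omega^{1/4}$, and $m=Knd$ with $1\le K\le R$. Let $P$ be a weighting with entries at most $R/b$, degrees at most $Rd$, and mass at least $m/2$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $P$ is $(cK^rnd,R^{v})$-rich for some $v\in\{v_1,v_2\}$.
\item[(ii)] $P$ gives mass at least $m/20$ to a block graph with at most $R^andb$ edges and complexity at most $R^and/\omega$.
\end{enumerate}
\end{theorem}

The theorem allows entries larger than $1/b$, where the codegree bounds of \citet{MS} are too weak to give richness. Losses of a power of $R$ are harmless in (ii). In (i), however, the total weight must be correct up to a constant.

\section{Lower bounds and examples}

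The known constructions show that both terms in Theorem \ref{thm:main} are needed.

\begin{corollary}\label{cor}
Fix $\varepsilon>0$ and let $n^{\varepsilon}d/n\le p\le1$. Then w.h.p.
\[
\ex(G(n,p),H)=\Theta\big(nd(\log n)^{1/(r-1)}+p^\gamma n^{1+\gamma}\big)
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $(pb)^\gamma=O\big((\log n)^{1/(r-1)}\big)$, for every $C_{2k}$ and every $K_{s,t}$;
\item[(b)] $H=C_{2k}$ with $k\in\{2,3,5\}$;
\item[(c)] $H=K_{s,t}$ with $s\in\{2,3\}$ or $t>(s-1)!$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first term we recall the argument of \citet{KKS}. By monotonicity we may take $p=\alpha d/n$, where $\alpha$ is a sufficiently small power of $n$. W.h.p.\ there are $\Theta(\alpha nd)$ edges and $O(\alpha^rnd)$ copies of $H$. Since $H$ is strictly $2$-balanced, the expected number of pairs of distinct $H$-subgraphs with at least two common edges is $o(nd)$. Delete an edge from each such pair, and delete the edges that lie in more than $C\alpha^{r-1}$ copies. The remaining $H$-subgraphs form a linear $r$-uniform hypergraph with $\Omega(\alpha nd)$ vertices. By \citet{DLR}, a linear $r$-uniform hypergraph with $N$ vertices and degrees at most $\Delta$ has an independent set of size $\Omega\big(N(\Delta^{-1}\log\Delta)^{1/(r-1)}\big)$. This gives the first term, and proves (a).

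\citet{MS} obtain the lower bound $\Omega(p^\gamma n^{1+\gamma})$ whenever there are graphs with $\Omega(n^{1+\gamma})$ edges that have girth greater than $2k$, or are $K_{s,t}$-free, respectively. Such graphs exist in cases (b) and (c) \citep{Ben,Bro,ARS}.
\end{proof}

For example, in this range of $p$,
\begin{align*}
\ex(G(n,p),C_6)&=\Theta\big(n^{6/5}(\log n)^{1/5}+p^{1/3}n^{4/3}\big),\\
\ex(G(n,p),K_{3,3})&=\Theta\big(n^{3/2}(\log n)^{1/8}+p^{2/3}n^{5/3}\big).
\end{align*}
The flat ranges therefore end at $p\asymp n^{-2/5}(\log n)^{3/5}$ and $p\asymp n^{-1/4}(\log n)^{3/16}$.

For cycles and $p=\alpha d/n$ with $2\le\alpha\le n^{1/(2k-1)^2}$, \citet{KKS} show that the order is $nd(\log\alpha)^{1/(2k-1)}$. For smaller $p$, a constant fraction of all edges can be kept. Thus the order of magnitude for $C_4$, $C_6$ and $C_{10}$ is determined at every density.

\section{Conclusions and future work}

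We have proved an upper bound that matches the random construction throughout the flat range, for all even cycles and complete bipartite graphs. The same bound matches the blow-up construction from the point where the two cross, whenever the required extremal graphs exist.

Three questions remain. First, for graphs such as $C_8$ and $K_{4,4}$, sharpness beyond the flat range depends on classical extremal problems that we do not address. Second, our proof does not give the leading constant. Third, the proof of Theorem \ref{thm:entropy} uses nothing about $H$ except its number of edges. Extending Theorem \ref{thm:main} to another graph with balanced supersaturation therefore comes down to an analogue of Theorem \ref{thm:inverse}.

\appendix
\section*{APPENDIX}

\section{Proof of Theorem \ref{thm:entropy}}

We first bound the rate at which revealed edges can rule out other edges. We then show that richness forces this rate to be large.

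\subsection{The entropy budget}
Let $\Phi(x)=x\log(x/\lambda)-x$ for $0\le x\le\lambda$, and $\Phi(x)=-\lambda$ for $x\ge\lambda$. This function is convex and nonpositive, and for $x>0$
\[
\Phi(0)-\Phi(x)+x\Phi'(x)=\min(x,\lambda).
\]
Put $\Psi_j=\E\sum_{f\in\Gamma}\Phi(P_j(f))$. Jensen's inequality gives $-mL\le|\Gamma|\Phi(m/|\Gamma|)\le\Psi_j\le0$. Since $P_j(f)$ is a martingale, convexity gives
\begin{equation}\label{eq:incr}
\Psi_j-\Psi_{j-1}\ge\E\sum_f\min(P_{j-1}(f),\lambda)\,\mathbf 1\{P_j(f)=0\}.
\end{equation}

Call $\mathbf i=(i_1<\dots<i_{r-1})$ a \emph{witness} for $f$ if $(e_{i_1},\dots,e_{i_{r-1}},f)$ is a copy and, for each $j\le r-2$, the graph
\[
\{e_i:i<i_j\}\cup\{e_{i_{j+1}},\dots,e_{i_{r-1}},f\}
\]
is $H$-free. In that case $P_{i_{r-1}}(f)=0$.

An edge $f$ has at most one witness with a given last index. Indeed, suppose that $\mathbf i$ and $\mathbf i'$ are two such witnesses. Let $j$ be the last place where they differ, say with $i_j<i'_j$. Then the $j$th graph associated with $\mathbf i'$ contains the copy associated with $\mathbf i$, a contradiction.

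Define
\[
q(\mathbf i)=\E\sum_f\min(P_{i_{r-1}-1}(f),\lambda)\,\mathbf 1\{\mathbf i\text{ is a witness for }f\}.
\]
Suppose that $\mathbf i'$ and $\mathbf i$ have the same last index $\tau$, and that $i'_j\le i_j$ for all $j$. We claim that $q(\mathbf i')\ge q(\mathbf i)$. Let $\pi$ be the permutation of $[\tau]$ that sends each $i'_j$ to $i_j$ and preserves the order of the other indices. It maps $[i'_j-1]$ into $[i_j-1]$. Hence, if $\mathbf i$ is a witness for $f$ in $(e_i)$, then $\mathbf i'$ is a witness for $f$ in $(e_{\pi(i)})$. The two sequences have the same law and the same $P_{\tau-1}$, which proves the claim.

If $i_1>T$, the claim applies to all $\binom T{r-2}$ choices of $i'_1<\dots<i'_{r-2}\le T$. By uniqueness of witnesses and \eqref{eq:incr},
\begin{equation}\label{eq:budget}
\binom T{r-2}q(\mathbf i)\le\Psi_{i_{r-1}}-\Psi_{i_{r-1}-1}.
\end{equation}

\subsection{Coupling with independent samples}
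Let $J=\lceil m/V^3\rceil$, and fix $\ell\in[T,2T)$ for now. Let $h_j$ be the conditional entropy of $e_{j+1}$ given $e_1,\dots,e_j$. It is nonincreasing in $j$ and lies in $[0,\log|\Gamma|]$. Put $\Delta_\ell=h_\ell-h_{\ell+rJ}$. For $\ell\le j\le\ell+rJ$ we have $\E\,\mathrm{KL}(\mu_j\|\mu_\ell)=h_\ell-h_j$, so Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\E\|\mu_j-\mu_\ell\|_1\le\sqrt{2\Delta_\ell}.
\end{equation}

We use the sequential coupling of \citet{Mar}. For $\ell<i\le\ell+rJ$, given all earlier variables, draw $(e_i,g_i)$ from a maximal coupling of $\mu_{i-1}$ and $\mu_\ell$. The sequence $(e_i)$ keeps its law. Given $e_1,\dots,e_\ell$, the variables $g_i,g_{i+1},\dots$ are independent with law $\mu_\ell$, and they are independent of all variables with index below $i$.

Call the index $i$ \emph{bad} if $g_i\ne e_i$, or if $\mu_j(g_i)<\mu_\ell(g_i)/2$ for some $\ell\le j<i$. The first event has probability $\frac12\E\|\mu_{i-1}-\mu_\ell\|_1$. For the second, apply Doob's inequality to the submartingale $(\mu_\ell(f)-\mu_j(f))_+$ and sum over $f$. This bounds its probability by $\E\|\mu_{i-1}-\mu_\ell\|_1$. By \eqref{eq:pinsker}, each index is bad with probability at most $3\sqrt{\Delta_\ell}$.

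If $P_\ell^{\le\lambda}$ is rich, choose $\theta$ as a function of $P_\ell$, with $M'=M$, and put $w=m^r\theta/M$. Otherwise put $w=0$. In the first case $w$ is a probability density with respect to $\mu_\ell^{\otimes r}$. Let $w_I$ be its marginal density on the coordinates in $I$, and write $w_{-j}=w_{[r]\setminus\{j\}}$. By \eqref{eq:codeg},
\begin{equation}\label{eq:marg}
\int w_I^2\,d\mu_\ell^{\otimes I}\le\max w_I\le VJ^{|I|-1}\qquad(\emptyset\ne I\subsetneq[r]).
\end{equation}

Split $(\ell,\ell+rJ]$ into $r$ consecutive intervals of length $J$. Choose $i_1<\dots<i_r$ independently and uniformly, one from each interval. From now on $w$ and its marginals are evaluated at $(g_{i_1},\dots,g_{i_r})$. We claim that for $j'\ne j$
\begin{equation}\label{eq:bad}
\E\big[w_{-j}\mathbf 1\{i_{j'}\text{ is bad}\}\big]\le\epsilon_\ell:=\big(3\cdot2^rV\sqrt{\Delta_\ell}\big)^{1/2}.
\end{equation}
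To see this, fix $i_{j'}$, and let $D$ be the average of $w_{-j}$ over the other indices. Two independent choices of these indices agree on exactly the coordinates in $I$, where $j'\in I\subseteq[r]\setminus\{j\}$, with probability at most $J^{1-|I|}$. The expected product of the two values of $w_{-j}$ is then bounded by \eqref{eq:marg}. Thus $\E D^2\le2^rV$, and the Cauchy--Schwarz inequality gives \eqref{eq:bad}.

\subsection{Richness produces witnesses}
Let $\mathcal S$ be the event that the following three conditions hold:
\begin{enumerate}
\item none of $i_1,\dots,i_{r-1}$ is bad;
\item $P_{i_{r-1}-1}(g_{i_r})\ge P_\ell(g_{i_r})/2$;
\item for each $j\le r-2$, the graph $\{e_i:i<i_j\}\cup\{g_{i_{j+1}},\dots,g_{i_r}\}$ is $H$-free.
\end{enumerate}
We bound the expectation of $w$ on each failure event by integrating out one variable, conditionally on the indices and on $e_1,\dots,e_\ell$.

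The failure of (1) involves only variables with index below $i_r$, so we may replace $w$ by $w_{-r}$. The failure of (2) involves only $g_{i_r}$ and variables with index below $i_{r-1}$. We may therefore replace $w$ by $w_{-(r-1)}$, and on this event $i_r$ is bad. The failure of (3) at $j$ involves only variables with index below $i_j$ and variables $g_i$ with $i>i_j$, so we may replace $w$ by $w_{-j}$. On this event one of $i_{j+1},\dots,i_r$ is bad, because the $e_i$ together form an $H$-free graph. Applying \eqref{eq:bad} in each case,
\[
\E[w\mathbf 1_{\mathcal S}]\ge\Pr(P_\ell^{\le\lambda}\text{ is rich})-r^2\epsilon_\ell .
\]

On $\mathcal S\cap\{w>0\}$, the tuple $\mathbf i=(i_1,\dots,i_{r-1})$ is a witness for $f=g_{i_r}$. Also $P_\ell(f)\le\lambda$, so by (2) we have $P_\ell(f)\le2\min(P_{i_{r-1}-1}(f),\lambda)$. We use $w\le m^r/M$ and sum over the values of $g_{i_r}$, which has conditional law $P_\ell/m$. This gives
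\[
\E[w\mathbf 1_{\mathcal S}]\le\frac{2m^{r-1}}M\,\E\,q(\mathbf i).
\]

Now average over $\ell$. The index $i_{r-1}$ takes each value with probability at most $1/T$. By \eqref{eq:budget}, the average of $q(\mathbf i)$ is at most $mL\big/\big(T\binom T{r-2}\big)$. The average of $\Delta_\ell$ is at most $rJ\log|\Gamma|/T$, and $J\le2m/V^3$. By Jensen's inequality, the average of $\epsilon_\ell$ is $O\big((m\log|\Gamma|/(TV))^{1/4}\big)$. Combining these estimates proves the theorem. \qed

\section{Proof of Theorem \ref{thm:inverse}}

The constant $a$ is chosen last, larger than every exponent of $R$ that occurs below. Thus each of these powers of $R$ is at most $\omega^{1/4}$, while $R\to\infty$. Powers of weightings are matrix powers. The weight of a walk or a homomorphism is the product of the weights of its edges.

Let $S$ be a weighting supported between disjoint sets $U$ and $W$. We say that $S$ is \emph{$\eta$-twin-free on $W$} if, for every $w\in W$, fewer than $\eta b$ vertices $w'\in W$ satisfy $S^2(w,w')\ge\eta d/b$. This property passes to restrictions. The part of the proof that depends on $H$ is the next lemma.

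\begin{lemma}\label{lem:twin}
There is a constant $a_0\ge2$ such that the following holds with $\eta=R^{-a_0}$. If alternative \textup{(i)} fails, then $P$ has a restriction $P_1$ of mass at least $m/4$ such that no bipartite restriction of $P_1$ with mass at least $m/32$ is $\eta$-twin-free on either side.
\end{lemma}

\subsection{From twins to blocks}
We first deduce the theorem from the lemma. Assume that (i) fails, and put $\xi=\eta^3$. Choose a partition $[n]=U\cup W$ such that the restriction $S_0$ of $P_1$ to the crossing edges has mass at least $m/8$.

Let $S$ be any restriction of $S_0$ with mass at least $m/32$. By the lemma, there are $w\in W$ and $\Lambda\subseteq W$ with $|\Lambda|=\lceil\eta b\rceil\le b$ and
\[
\sum_uS(u,w)S(u,\Lambda)\ge\eta^2d,\qquad\text{where }S(u,\Lambda)=\sum_{w'\in\Lambda}S(u,w').
\]
The vertices $u$ with $S(u,\Lambda)<\xi$ contribute at most $\xi Rd\le\eta^2d/2$. Since $S(u,w)\le R/b$, the edges between $\Lambda$ and the other vertices $u$ have mass at least $\eta^2db/(2R)\ge\xi db$. Remove these edges and assign the set $\Lambda$ to them.

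Start with $S_0$ and repeat this step until the remaining mass is below $m/32$. The removed edges form a restriction $S_1$ of mass at least $3m/32$. Run the same procedure on $S_1$ with $U$ and $W$ exchanged. It removes a restriction $S_2$ of mass at least $m/16$. Each edge $uw$ of $S_2$ now has two assigned sets, $\Lambda'\subseteq U$ and $\Lambda\subseteq W$, with
\[
u\in\Lambda',\qquad w\in\Lambda,\qquad P(u,\Lambda)\ge\xi,\qquad P(w,\Lambda')\ge\xi .
\]
Each procedure takes at most $Rn/(\xi b)$ steps, so each of the two lists of sets has total size at most $\xi^{-2}n$. It follows that, for each list, there are at most $R\xi^{-3}nd$ pairs consisting of a vertex $x$ and a listed set $\Lambda$ with $P(x,\Lambda)\ge\xi$.

Call a vertex \emph{ordinary} if it lies in at most $\xi^{-3}$ listed sets. At most $2\xi n$ vertices are not ordinary, and their edges have mass $o(m)$. Let $\nu(\Lambda',\Lambda)$ be the number of ordinary $u\in\Lambda'$ with $P(u,\Lambda)\ge\xi$. The sum of $\nu$ over all pairs is at most $R\xi^{-6}nd$. Call a pair \emph{dense} if $\nu(\Lambda',\Lambda)\ge\xi^7b$. There are at most $\xi^{-14}nd/b$ dense pairs.

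Consider the edges $uw$ of $S_2$ with ordinary ends whose assigned pair is not dense. There are at most $R\xi^{-6}nd$ possible triples $(\Lambda',w,\Lambda)$. Each accounts for fewer than $\xi^7b$ vertices $u$. These edges therefore have mass at most $R^2\xi nd=o(m)$.

Hence the union of the blocks given by the dense pairs has mass at least $m/20$. It has at most $\xi^{-14}ndb$ edges, and its complexity is at most $\max\{2\xi^{-2}n,\xi^{-14}nd/b\}$. This gives (ii).

\subsection{Proof of Lemma \ref{lem:twin} for $K_{s,t}$}
Put $q=1/b$. Then $dq^{t-1}=1$ and $d^s/n^{s-1}=q^{s-1}$. Set
\[
V_1=R^{r+3},\qquad Y=V_1^{3r},\qquad\rho=R^{r+1}Y^t,\qquad\eta=\rho^{-3r}.
\]
We write homomorphisms from $K_{s,t}$ as $(\mathbf u;w_1,\dots,w_t)$ with $\mathbf u\in[n]^s$. Let $\kappa(\mathbf u)=\sum_w\prod_iP(u_i,w)$, and call $\mathbf u$ \emph{large} if $\kappa(\mathbf u)\ge Yq^{s-1}$. Put
\[
\theta_0(\mathbf u)=\min\{1,Yq^{s-1}/\kappa(\mathbf u)\}^{t-1}.
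\]
Then $\theta_0\kappa^h\le(Yq^{s-1})^h$ for $0\le h\le t-1$. With the factor $\theta_0$, the non-injective homomorphisms have total weight at most
\[
s^2n(Rd)^{s-1}Rq\,(Yq^{s-1})^{t-1}+t^2n(Rd)^s(Rq)^s(Yq^{s-1})^{t-2}=o(nd).
\]

Suppose that $\theta\le\theta_0$, and that the edges indexed by $I$ cover $i$ vertices on the side of size $s$ and $j$ vertices on the other side. Their images determine the images of these vertices in at most $2^r$ ways. The other edges among these vertices contribute at most $(Rq)^{ij-|I|}$. Sum first over the $t-j$ free vertices $w$, and then over the $s-i$ free vertices $u$. The $I$-codegrees are at most
\begin{equation}\label{eq:kst}
2^r(Rq)^{ij-|I|}(Yq^{s-1})^{t-j}\big(Rd(Rq)^{j-1}\big)^{s-i}
\le2^rR^r\,Y^{t-j}\,q^{(t-j)(i-1)+ij-|I|}.
\end{equation}

Suppose first that $\sum_{\mathbf u\text{ large}}\kappa(\mathbf u)\ge nd^s/R$. Take $\theta=\theta_0$ on the copies with $\mathbf u$ large, and $\theta=0$ elsewhere. Then $M'\ge Y^{t-1}nd/(2R)\ge K^rnd$, and $M'/m\ge Y^{t-1}/(2R^2)$. For $|I|=1$, the bound \eqref{eq:kst} is at most $V_1M'/m$. For $|I|\ge2$, either $j\ge2$, or $j=1$ and $i\ge2$. In both cases we gain a further factor $1/Y=V_1^{-3r}$. So (i) holds with $R^v=V_1$.

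We may therefore assume that this sum is less than $nd^s/R$. Take $P_1=P$. Suppose that a restriction $S$ between $U$ and $W$ has mass at least $m/32$ and is $\eta$-twin-free on $W$. Consider the homomorphisms into $S$ for which all $w_j$ lie in $W$ and $\mathbf u$ is not large. By convexity, the stars $(\mathbf u;w)$ of this kind have weight at least $n(Kd/32)^s-nd^s/R$. By convexity again, the homomorphisms have weight $\Omega\big(n^s(K^sq^{s-1})^t\big)=\Omega(K^rnd)$. Those with $S^2(w_j,w_{j'})\ge\eta dq$ for some $j\ne j'$ have weight at most
\[
t^2\cdot n\eta b\cdot(R^2dq)^s(Yq^{s-1})^{t-2}=t^2R^{2s}Y^{t-2}\eta\,nd=o(nd).
\]
Discard these and the non-injective ones, and let $\theta$ be the indicator of the rest. Then $M'\ge cK^rnd\ge cm$.

By \eqref{eq:kst}, every codegree is at most $c\rho$. Let $2\le|I|<r$. If $j\ge2$ and $i<s$, the sum over a free vertex $u$ is at most $\eta dq(Rq)^{j-2}$, which gains a factor $\eta$. In all other cases the exponent of $q$ in \eqref{eq:kst} is positive, and $q\le\eta$. These codegrees are thus at most $c\rho^{1-3r}$, and (i) holds with $R^v=\rho$. This proves the lemma for $K_{s,t}$.

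\subsection{Proof of Lemma \ref{lem:twin} for $C_{2k}$}
Here $b=d^{k-1}$ and $d^{2k}=nd$. Set
\[
Y=R^{5k},\qquad\rho=R^2Y,\qquad\delta=\rho^{-4},\qquad\zeta=\rho^{-6k^2},\qquad\eta=\rho^{-21k^2}.
\]
We control degenerate closed walks by spectral moments and H\"older's inequality, a device also used by \citet{Jan}.

\medskip\noindent\emph{Step 1: regularization.}
Among the weightings $Q\le P$ with the same support as $P$, choose one that minimizes
\[
\frac1{4k}\tr Q^{2k}-Y\sum_{e:\,P(e)>0}P(e)\log Q(e).
\]
A minimizer exists, because the objective tends to infinity as any $Q(e)$ tends to zero. The first-order conditions are
\begin{equation}\label{eq:foc}
Q(e)\,Q^{2k-1}(e)\le YP(e),\qquad\text{with equality if }Q(e)<P(e).
\end{equation}
Summing over the edges at a vertex $x$ gives $Q^{2k}(x,x)\le YRd$. We also have $Q^2(x,x)\le R^2d^{2-k}$. H\"older's inequality for the spectral measure at $x$ bounds the diagonal entries of $(Q^2)^{h/2}$. The Cauchy--Schwarz inequality then gives, for all $x,y$ and $2\le h\le2k$,
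\begin{equation}\label{eq:walk}
Q^h(x,y)\le R^2\,Y^{\frac{h-2}{2k-2}}\,d^{1-k+h/2}\le\rho\,d^{1-k+h/2}.
\end{equation}
The last bound also holds for $h=1$.

We record two consequences. First, the closed walks of length $2k$ with a repeated vertex have $Q$-weight at most $r^2n\rho^2d^{2-k}=o(nd)$. Second, suppose that the edges outside $I$ form $g$ arcs of the cycle. The completions of given edges $(f_i)_{i\in I}$ have $Q$-weight at most $2^r\rho^gd^{1-|I|/2-(g-1)(k-1)}$. This is at most $2^r\rho^kd^{-1/2}\le\rho^{-3r}$, unless $I$ is a single edge or two adjacent edges. In what follows we only need to check \eqref{eq:codeg} for these two types.

Suppose that the edges with $Q<P$ have $P$-mass at least $m/4$. Take $\theta=\prod_iQ(f_i)/P(f_i)$ on all copies in the support of $P$. By \eqref{eq:foc}, $\tr Q^{2k}\ge Ym/2$, so $M'\ge Ym/4\ge K^rnd/4$. Single edges have codegree at most $2Y$, again by \eqref{eq:foc}. Adjacent pairs have codegree at most $2^rR^2Y^{1-1/(k-1)}\le Y/(4R^2)$, by \eqref{eq:walk}. Hence (i) holds with $R^v=R$.

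Otherwise, let $P_1$ be the restriction of $P$ to the edges with $Q=P$. It has mass at least $m/4$. Suppose that a restriction $S$ of $P_1$ between $U$ and $W$ has mass at least $m/32$ and is $\eta$-twin-free on $W$. We show that (i) holds with $R^v=\rho$.

Put $D=Kd/64$, and repeatedly delete vertices of degree less than $D$. We may then assume that $S$ has mass at least $nD$ and minimum degree at least $D$. By \eqref{eq:walk}, $S^2(w,w')\le\rho d/b$ and $\sum_{w'}S^2(w,w')^2\le\rho d^2/b$. Twin-freeness therefore gives
\begin{equation}\label{eq:theta}
\Theta:=\sum_{w,w'\in W}S^2(w,w')^3\le2\eta\rho^3\,\frac{nd^3}{b^2}\le\rho^{-20k^2}\frac{nd^3}{b^2}.
\end{equation}

\medskip\noindent\emph{Step 2: tight pairs.}
Call $(x,y)$ \emph{tight} if $Q^{2k-2}(x,y)\ge\delta$. We claim that each $x$ has at most $\rho^{5k}b$ tight partners. Split $Q^{2k-2}$ into two parts, according to whether the square of the eigenvalue of $Q$ exceeds $2\rho d/\delta$. Since $Q^{2k}(x,x)\le\rho d$, the part with the large eigenvalues has entries at most $\delta/2$ in absolute value. Each row of the other part has squared norm at most $(2\rho d/\delta)^{k-2}\rho d$. The number of tight partners is thus at most $4\delta^{-2}(2\rho d/\delta)^{k-2}\rho d\le\rho^{5k}b$.

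\medskip\noindent\emph{Step 3: admissible walks.}
Let $A$ be the submatrix of $S^2$ indexed by $U$. It is positive semidefinite. If $k$ is odd, let $\mathcal E$ be the set of pairs $(u,u')$ with $A(u,u')\ge\zeta/b$. If $k$ is even, let $\mathcal E=\emptyset$. We claim that the walks $uwu'$ with $w\in W$ and $(u,u')\notin\mathcal E$ have $S$-weight at least $nD^2/4$.

For even $k$ this follows from the minimum degree. Let $k$ be odd, so that $k\ge3$. The number of ordered triples with all three pairs in $\mathcal E$ is at most
\[
(b/\zeta)^3\tr Q^6\le\rho\zeta^{-3}nd^3b^2 .
\]
Let $t_w$ be the sum of $\prod_{i=1}^3S(u_i,w)$ over these triples. We have
\[
\sum_{u_1,u_2,u_3\in U}\Big(\sum_{w}\prod_{i=1}^3S(u_i,w)\Big)^2=\Theta,
\]
so the Cauchy--Schwarz inequality and \eqref{eq:theta} give $\sum_wt_w=o(nd^3)$. Let $d_w$ be the degree of $w$, and let $n_w$ be the weight of the walks in the claim with middle vertex $w$. Every triple not counted in $t_w$ has a pair outside $\mathcal E$, so $d_w^3-t_w\le3d_wn_w$. Hence
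\[
\sum_wn_w\ge\frac13\sum_wd_w^2-\frac1{3D}\sum_wt_w\ge\frac{nD^2}4 .
\]

Call a walk $x_0x_1\dots x_k$ in $S$ \emph{admissible} if $x_0\in U$, $(x_0,x_2)\notin\mathcal E$, and no pair $(x_{i-1},x_{i+1})$ is tight. The walks with the first two properties have weight at least $nD^k/4$. By Step 2, those with a tight pair have weight at most $k\cdot n\rho^{5k}b\cdot(\rho d/b)(Rd)^{k-2}=o(nd^k)$. So the admissible walks have weight at least $nD^k/5$.

Two admissible walks $(x_i)$ and $(x'_i)$ with the same first and last vertices form a closed walk. By the Cauchy--Schwarz inequality, these closed walks have weight at least $D^{2k}/25=\Omega(K^rnd)$.

\medskip\noindent\emph{Step 4: the two junctions.}
The closed walks for which $(x_1,x'_1)$ is tight have weight at most
\[
\sum_{\substack{w,w'\in W\\ \text{tight}}}S^2(w,w')\,Q^{2k-2}(w,w')\le\rho\,(n\rho^{5k}b)^{2/3}\Theta^{1/3}=o(nd),
\]
by H\"older's inequality and \eqref{eq:theta}. If $k$ is even, the same bound applies to $(x_{k-1},x'_{k-1})$, because these vertices also lie in $W$.

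If $k$ is odd, they lie in $U$, and we use $\mathcal E$. Let $B$ be the matrix $A$ with its entries in $\mathcal E$ set to zero, and put $F=BA^{(k-3)/2}$. The closed walks for which $(x_{k-1},x'_{k-1})$ is tight have weight at most
\[
\sum_{x_0}\ \sum_{(u,u')\text{ tight}}F(x_0,u)F(x_0,u')A(u,u')\le\rho^{5k+1}d\,\tr(B^2A^{k-3}).
\]
We have $\tr B^2\le(\zeta/b)\,n(Rd)^2\le\zeta\rho nd^{3-k}$. By entrywise comparison, $\tr(B^2A^{k-2})\le\tr Q^{2k}\le\rho nd$. H\"older's inequality in an eigenbasis of $A$ gives
\[
\tr(B^2A^{k-3})\le(\tr B^2)^{\frac1{k-2}}\big(\tr(B^2A^{k-2})\big)^{\frac{k-3}{k-2}}\le\zeta^{\frac1{k-2}}\rho n .
\]
Since $\zeta^{1/(k-2)}\le\rho^{-6k}$, these closed walks also have weight $o(nd)$.

Discard the closed walks with a tight pair at either junction, and those with a repeated vertex. Let $\theta$ be the indicator of the remaining copies. Then $M'\ge cK^rnd\ge cm$. Single edges have codegree at most $2Y\le c\rho$, by \eqref{eq:foc}. The ends of two adjacent edges in a remaining copy are never tight, so adjacent pairs have codegree at most $2^r\delta\le c\rho^{-2}$. Thus (i) holds with $R^v=\rho$. This completes the proofs of the lemma and of Theorem \ref{thm:inverse}. \qed

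\section{Proof of Theorem \ref{thm:main}}

Put $N=ndb$. Call a graph on $[n]$ \emph{tame} if it is $H$-free and has maximum degree at most $d(\log n)^3$. In the first two subsections we assume that $(pb)^\gamma\le(\log n)^3$.

\subsection{Finding a block graph}

\begin{proposition}\label{prop:step}
There is a constant $C_1\ge16$ with the following property. Let $(\log n)^{C_1}\le X\le n$, let $\Gamma$ be a fixed graph with at most $XN$ edges, and let $m=\lceil C_1(\log X)^{1/(r-1)}nd\rceil$. With probability at least $1-e^{-m}$, every tame subgraph of $\Gamma\cap G(n,p)$ with $m$ edges has at least $m/20$ edges in some block graph with at most $X^{1/4}N$ edges and complexity at most $nd\,\omega^{-3/4}$.
\end{proposition}

\begin{proof}
Let $R=X^{\alpha}$, where $\alpha\in(0,1)$ is a constant small enough that $R^a\le\min(X,\omega)^{1/4}$. Put $\varepsilon=\alpha/48$, $\lambda=R/b$ and $K=m/(nd)$. If $C_1$ is large, then $R\ge\max\{K,(\log n)^3,(4epb)^2\}$.

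Suppose that the conclusion fails with probability greater than $e^{-m}$. Condition on failure, and select a violating subgraph $G$ by a fixed rule. Define $P_\ell$ from the law of $G$. Its degrees are at most $Rd$. It gives mass less than $m/20$ to every block graph as in the statement, because every value of $G$ does.

We first show that the large entries of $P_\ell$ carry little mass. Let $\ell\le\varepsilon m$. The set $\{f:P_\ell(f)>\lambda\}$ is a deterministic function $Z(F)$ of $F=\{e_1,\dots,e_\ell\}$, and $|Z(F)|\le mb/R$. Consider the event that some possible $F\subseteq\Gamma\cap G(n,p)$ with $|F|\le\varepsilon m$ has at least $m/4$ edges of $G(n,p)$ in $Z(F)\setminus F$. Since $|\Gamma|p\le X^2m$, its unconditional probability is at most
\[
\sum_{j\le\varepsilon m}\binom{|\Gamma|}jp^j\Big(\frac{4epb}R\Big)^{m/4}\le X^{3\varepsilon m}R^{-m/8}=R^{-m/16}\le e^{-2m}.
\]
Its conditional probability is at most $e^{-m}$. Therefore
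\[
\E\sum_{f\in Z(F)}P_\ell(f)=\E|G\cap Z(F)|\le m/4+\varepsilon m+me^{-m}\le m/3 .
\]
By Markov's inequality, $P_\ell^{\le\lambda}$ has mass at least $m/2$ with probability at least $1/3$. Alternative (ii) of Theorem \ref{thm:inverse} is excluded. So on this event $P_\ell^{\le\lambda}$ is $(cK^rnd,R^v)$-rich for some $v\in\{v_1,v_2\}$.

Now apply Theorem \ref{thm:entropy} with $T=\lfloor\varepsilon m/2\rfloor$, once for each value of $v$. Here $L\le1+\log(RX)\le3\log X$. We obtain
\[
\frac13\le C\left[\frac{\log X}{K^{r-1}}+\Big(\frac{\log n}R\Big)^{1/4}\right]\le\frac C{C_1^{r-1}}+o(1),
\]
where $C$ does not depend on $C_1$. This is a contradiction when $C_1$ is large.
\end{proof}

\subsection{Removing the last polylogarithmic factor}
Here we follow \citet{MS}. For a hypergraph $\mathcal H$, let $\Delta_j(\mathcal H)$ be the largest number of hyperedges that contain a given $j$-set.

\begin{theorem}[{\citealp[Proposition 3.1]{BMS}}]\label{thm:BMS}
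For all $r$ and $C$ there is $\delta>0$ with the following property. Let $0<\tau<1$, and let $\mathcal H$ be a nonempty $r$-uniform hypergraph on a set $\Gamma$ such that
\begin{equation}\label{eq:bal}
\Delta_j(\mathcal H)\le C\tau^{j-1}e(\mathcal H)/|\Gamma|\qquad(1\le j\le r).
\end{equation}
Then there is a function $f$ such that every independent set $G$ has a subset $F$ with $|F|\le r\tau|\Gamma|$, $G\subseteq F\cup f(F)$, $f(F)\subseteq\Gamma$ and $|f(F)|\le(1-\delta)|\Gamma|$.
\end{theorem}

Put $\varphi=\gamma/(1-\gamma)$. The next lemma is the balanced supersaturation theorem of \citet{MS} in our notation.

\begin{lemma}\label{lem:sup}
Let $\Gamma\subseteq K_n$ have $xN$ edges, where $x=n^{o(1)}$. Then some nonempty family $\mathcal H$ of $H$-subgraphs of $\Gamma$ satisfies \eqref{eq:bal} with $C=C(H)$ and $\tau=\max(1,x^{-\varphi})/(xb)$.
\end{lemma}

\begin{proof}
For $C_{2k}$, write $|\Gamma|=\kappa n^{1+1/k}$, so that $\kappa=xb^{1-1/k}\to\infty$. Theorem 1.5 of \citet{MS} gives a family with $e(\mathcal H)=\Omega(\kappa^{2k}n^2)$ and $\Delta_j=O(\kappa^{2k-j-(j-1)/(k-1)}n^{1-1/k})$ for $j<2k$. This is \eqref{eq:bal} for $j<r$, because $\tau\ge\kappa^{-k/(k-1)}$. For $j=r$ we use $\kappa^{2k-1}n^{1-1/k}=(xb)^{r-1}$.

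For $K_{s,t}$ we recall their greedy argument. Put $D=|\Gamma|/n$ and $y=D^s/n^{s-1}=x^sb$, so that $y\le D$ and $y\to\infty$. Let $\kappa$ be a large constant, and put $D_{ij}=\kappa^{i+j-2}D^{s-i}y^{t-j}$. View a $K_{s,t}$ as an ordered pair of vertex sets. Take a maximal family $\mathcal H$ in which each pair $(A,B)$, with $|A|=i\ge1$ and $|B|=j\ge1$, lies in at most $D_{ij}$ members. Call the pair saturated if it lies in at least $D_{ij}/2$ members. By maximality, $\mathcal H$ contains every $K_{s,t}$ with no saturated subpair.

If at least half of the edges are saturated in some orientation, then $e(\mathcal H)=\Omega(nDD_{11})$. Otherwise, delete the saturated edges. For any $(A,B)$, at most $2sD/\kappa$ new vertices $u$ make $(A\cup\{u\},B)$ saturated, and at most $2ty/\kappa$ new vertices $w$ make $(A,B\cup\{w\})$ saturated. Greedy choice and convexity give $\Omega(nD^s)$ stars $K_{s,1}$ with no saturated subpair. An average $s$-set thus has $\Omega(y)$ such centers. Choosing $t$ centers greedily and using convexity again, we get $e(\mathcal H)=\Omega(n^sy^t)=\Omega(nDD_{11})$.

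A set of edges that spans $i$ and $j$ vertices on the two sides has at most $ij$ elements. It therefore suffices to check that $D^{1-i}y^{1-j}\le\tau^{ij-1}$. After taking logarithms, this inequality is affine in each of $i$ and $j$. It holds at the four corners, because $\tau\ge1/y\ge1/D$ and $D^{s-1}y^{t-1}=(xb)^{r-1}$.
\end{proof}

\begin{proposition}\label{prop:last}
There is a constant $C_2$ with the following property. Let $\Gamma$ be a fixed graph with at most $(\log n)^{C_1}N$ edges, and let $m=\lceil C_2nd((\log n)^{1/(r-1)}+(pb)^\gamma)\rceil$. With probability at least $1-e^{-m}$, the graph $\Gamma\cap G(n,p)$ has no $H$-free subgraph with $m$ edges.
\end{proposition}

\begin{proof}
Let $K=m/(nd)$, and let $\delta$ be given by Theorem \ref{thm:BMS} and Lemma \ref{lem:sup}. For a small constant $\varepsilon$, put $z_i=(1-\delta)^{-i}$ and $x_i=(\varepsilon K)^{-1/\varphi}z_i$. Since $1/\gamma=1+1/\varphi$, we have $x_iNp\le\varepsilon mz_i$ if $C_2$ is large in terms of $\varepsilon$. Let $h\ge0$ be minimal with $|\Gamma|\le x_hN$. Then $h=O(\log\log n)$.

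Let $G\subseteq\Gamma$ be $H$-free with $m$ edges. Starting with the container $\Gamma$, perform the following step for $i=h,\dots,1$. If the container has at most $x_{i-1}N$ edges, put $F_i=\emptyset$ and keep it. Otherwise, apply Lemma \ref{lem:sup} and Theorem \ref{thm:BMS} to the part of $G$ inside it. This gives a set $F_i\subseteq G$, and we pass to the container $f(F_i)\setminus F_i$. For a constant $C\ge1$,
\[
|F_i|\le s_i:=C(nd+\varepsilon mz_i^{-\varphi}).
\]
Each container is determined by the earlier sets $F_i$. These sets are disjoint from one another and from the last container. If $\varepsilon$ is small, then
\[
\sum_{i=1}^hs_i\big(1+(1+\varphi)\log z_i\big)=O\big(nd(\log\log n)^2+\varepsilon m\big)\le m/2 .
\]
In particular, the last container has at most $x_0N$ edges and contains at least $m/2$ edges of $G$.

We take a union bound over the sets $F_i$, using $x_iNp/s_i\le z_i^{1+\varphi}$. The probability that $G(n,p)$ contains such a $G$ is at most
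\[
(2e\varepsilon)^{m/2}\prod_{i=1}^h\sum_{j\le s_i}\frac{(x_iNp)^j}{j!}\le(2e\varepsilon)^{m/2}\prod_{i=1}^h\big(ez_i^{1+\varphi}\big)^{s_i}\le(2e^2\varepsilon)^{m/2}\le e^{-m}.\qedhere
\]
\end{proof}

\subsection{Tame subgraphs}

\begin{proposition}\label{prop:tame}
There is a constant $C_3$ such that, for every $p$, with probability at least $1-e^{-nd/2}$, every tame subgraph of $G(n,p)$ has fewer than $C_3nd\big((\log n)^{1/(r-1)}+(pb)^\gamma\big)$ edges.
\end{proposition}

\begin{proof}
A tame graph has at most $nd(\log n)^3$ edges, so we may assume that $(pb)^\gamma\le(\log n)^3$. Let $\mathcal B$ be the family of block graphs of complexity at most $nd\,\omega^{-1/2}$. It contains $K_n$, and $|\mathcal B|=e^{o(nd)}$. Let $X_i=n^{2^{-i}}$, and let $h$ be the first index with $X_h<(\log n)^{C_1}$.

With probability at least $1-e^{-nd/2}$, the conclusion of Proposition \ref{prop:step} holds for every $X_i$ with $i<h$ and every eligible $\Gamma\in\mathcal B$, and the conclusion of Proposition \ref{prop:last} holds for every eligible $\Gamma\in\mathcal B$. Assume this event. Write $m_i$ for the value of $m$ in Proposition \ref{prop:step} at $X=X_i$.

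Let $G_0\subseteq G(n,p)$ be tame, and put $\Gamma_0=K_n$. Suppose that $i<h$ and that $G_i\subseteq G_0\cap\Gamma_i$, where $\Gamma_i\in\mathcal B$ and $|\Gamma_i|\le X_iN$. As long as at least $m_i$ edges of $G_i$ are uncovered, choose $m_i$ of them, and use Proposition \ref{prop:step} to cover at least $m_i/20$ of these by a block graph. This stops after at most $20(\log n)^3$ rounds. The union $\Gamma_{i+1}$ of the block graphs lies in $\mathcal B$, and
\[
|\Gamma_{i+1}|\le20(\log n)^3X_i^{1/4}N\le X_{i+1}N .
\]
The graph $G_{i+1}=G_i\cap\Gamma_{i+1}$ omits fewer than $m_i$ edges of $G_i$.

Since $\log X_i=2^{-i}\log n$, we have $\sum_{i<h}m_i=O\big(nd(\log n)^{1/(r-1)}\big)$. Proposition \ref{prop:last} bounds $|G_h|$, and the result follows.
\end{proof}

\subsection{Removing the degree condition}
We finish with a regularization in the style of \citet{ES}. By \eqref{eq:MS} we may assume that $(pb)^\gamma\le(\log n)^2$. Write $d=n^\sigma$ and $b=n^\beta$. For $n'\le n^{\beta/2}$ we have $n'p\le n^{-\beta/3}$. A union bound then shows that w.h.p.\ every set of $n'\le n^{\beta/2}$ vertices spans at most $6n'/\beta$ edges of $G(n,p)$. We also have
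\[
\sum_{n'>n^{\beta/2}}n^{n'}\exp\big(-(n')^{1+\sigma}/2\big)=o(1).
\]
So w.h.p.\ Proposition \ref{prop:tame}, with $n'$ in place of $n$, holds on every set of $n'>n^{\beta/2}$ vertices. Assume both events.

Let $K_0=3C_3\big((\log n)^{1/(r-1)}+(pb)^\gamma\big)$. Suppose that $G\subseteq G(n,p)$ is $H$-free and has at least $K_0n^{1+\sigma}$ edges. Choose $U$ to maximize $\kappa=e(G[U])/|U|^{1+\sigma}$, and put $n'=|U|$. Then $\kappa\ge K_0\to\infty$, so $n'>n^{\beta/2}$.

Let $U_0$ consist of the $\lceil\varepsilon n'\rceil$ vertices of largest degree in $G[U]$, where $\varepsilon$ is a small constant. Cover $U\setminus U_0$ by at most $2/\varepsilon$ sets of size at most $|U_0|$. By the choice of $U$, the number of edges of $G[U]$ that meet $U_0$ is at most
\[
(2/\varepsilon)\,\kappa\,(3\varepsilon n')^{1+\sigma}\le\kappa(n')^{1+\sigma}/2 .
\]
After deleting them, the maximum degree is at most $2\kappa(n')^\sigma/\varepsilon$. Keep each remaining edge independently with probability $K_0/\kappa$. By Chernoff's inequality, some outcome has at least $K_0(n')^{1+\sigma}/3$ edges and maximum degree at most $4K_0(n')^\sigma/\varepsilon$.

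Since $K_0=O\big((\log n')^2\big)$, this graph is tame on $U$. Since $n'\le n$, it has at least
\[
C_3(n')^{1+\sigma}\big((\log n')^{1/(r-1)}+(p(n')^\beta)^\gamma\big)
\]
edges. This contradicts Proposition \ref{prop:tame} on $U$, and Theorem \ref{thm:main} follows. \qed

\end{document}
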